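\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\algrule}{\par\medskip\hrule\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{How to Repeat Free Games and Games on Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that strong parallel repetition holds for all free two-prover games. If the two questions are independent, the answers have length $s$, and the value is $1-\varepsilon$, then the $n$-fold repetition has value at most $\exp(-\Omega(\varepsilon n/s))$. The dependence on $\varepsilon$ is optimal. The previous bound, due to Barak, Rao, Raz, Rosen, and Shaltiel, had $\varepsilon^2$ in place of $\varepsilon$.

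For games with arbitrary predicates and fixed answer alphabets on a graph with spectral gap $\lambda$, we prove the bound $\exp(-\Omega(\varepsilon\sqrt\lambda\, n/\log^4(2/\varepsilon\lambda)))$. This lowers the exponent of $\varepsilon$ in a theorem of Raz and Rosen from $2$ to $1+o(1)$.

Both proofs round a strategy for the repeated game by propagation from a random initial vertex, as Makarychev and Makarychev~\cite{MM} round an SDP solution for Unique Games. Background and applications can be found in~\cite{Raz98,Hol,BRRRS,RR,DS}.
\end{abstract}

\section{Preliminaries: Games, Expanders and Repetition}

\subsection{Games and Expanders}

\begin{definition}[Two-Prover Game]
A game $G$ consists of finite question sets $\cX,\cY$, finite answer sets $\cA,\cB$, a distribution $\mu$ on $\cX\times\cY$, and a predicate $V$. A pair $(x,y)$ is drawn from $\mu$. Alice sees $x$ and answers $a$, Bob sees $y$ and answers $b$, and they win if $V(x,y,a,b)=1$. The value $\val(G)$ is the largest probability of winning. In the game $G^n$, the players receive $n$ independent pairs of questions at once and must win in every coordinate.
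\end{definition}

Shared and private randomness do not change the value. We assume that every question has positive probability and that $q=|\cA||\cB|\geq 2$. The \emph{answer length} is $s=\ln q$. The game is \emph{free} if $\mu$ is the product of its marginals $\mu_X$ and $\mu_Y$.

We regard $\mu$ as a weighted bipartite graph whose vertices are the questions. A \emph{random vertex} is a uniformly chosen endpoint of an edge drawn from $\mu$. For $\lambda\in(0,1]$, the graph is a \emph{$\lambda$-expander} if the second smallest eigenvalue of its normalized Laplacian is at least $\lambda$. Equivalently, every real function $h$ on the vertices satisfies
\begin{equation}\label{eq:gap}
\Var_v h(v)\leq \frac{1}{2\lambda}\,\E_{(x,y)\sim\mu}\,(h(x)-h(y))^2 .
\end{equation}
The graph of a free game is a $1$-expander.

\subsection{Results of Barak, Rao, Raz, Rosen, and Shaltiel, and of Raz and Rosen}

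Let $\val(G)=1-\varepsilon$. Raz~\cite{Raz98} showed that $\val(G^n)$ decays exponentially. Holenstein~\cite{Hol} obtained the bound $\exp(-\Omega(\varepsilon^3n/s))$. Rao~\cite{Rao} obtained $\exp(-\Omega(\varepsilon^2 n))$ for projection games, in which the questions and one player's answer determine the only acceptable answer of the other. A bound whose rate is linear in $\varepsilon$ is called \emph{strong}. No better dependence is possible, since $\val(G^n)\geq(1-\varepsilon)^n$. Raz~\cite{Raz11} showed that strong repetition fails for the odd cycle game.

Barak, Rao, Raz, Rosen, and Shaltiel~\cite{BRRRS} proved strong repetition for free \emph{projection} games. Raz and Rosen~\cite{RR} extended this to projection games on expanders (see also~\cite{DS}). For arbitrary predicates, these two papers give
$$\exp(-\Omega(\varepsilon^2n/s))\qquad\text{and}\qquad\exp(-\Omega(\mathrm{poly}(\lambda)\,\varepsilon^2n/s)),$$
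respectively. Whether the square is necessary remained open. Chung, Wu, and Yuen~\cite{CWY} highlighted this question. They obtained the rate $\varepsilon^{3/2}$ for free entangled games and suggested that classical free games might decay more slowly.

We settle the question for free games: Theorem~\ref{thm:free} gives
$$\val(G^n)\leq\exp(-\Omega(\varepsilon n/s)).$$
Some dependence on $s$ is unavoidable, by an example of Feige and Verbitsky~\cite{FV}. For games on $\lambda$-expanders, Theorem~\ref{thm:exp} gives
$$\val(G^n)\leq\exp\left(-\Omega\left(\frac{\varepsilon\sqrt\lambda\; n}{q^4\ln^4(q/\varepsilon\lambda)}\right)\right).$$
The power of $\lambda$ here cannot be lowered. The odd cycle game of length $m$ has $q=4$, $\varepsilon=\Theta(1/m)$ and $\lambda=\Theta(1/m^2)$, while $\val(G^n)\geq\exp(-O(n/m^2))$ for large $n$~\cite{Raz11}. Our second bound falls short of strong repetition by a polylogarithmic factor, and it improves on~\cite{RR} only when $q$ is at most a small power of $1/\varepsilon$. We do not know whether the rate $\varepsilon\sqrt\lambda/s$ always holds.

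Our starting point is the algorithm of Makarychev and Makarychev~\cite{MM} for Unique Games on expanders. It chooses one random vertex and one random state, and propagates that state to all vertices that pass a random threshold. The spectral gap serves only to show that many vertices are reached, and the boundary of the reached set is estimated separately. In Section~\ref{sec:free} we propagate from a random vertex of the repeated game. In Section~\ref{sec:exp} we use the whole scheme. With an arbitrary predicate, one answer no longer determines the neighboring answers, and most of our work goes into overcoming this.

\subsection{Conditioning and the Hellinger Relaxation}

Fix an optimal deterministic strategy for $G^n$. Denote the questions by $X=(X_i)$ and $Y=(Y_i)$, and the answers by $A_i=A_i(X)$ and $B_i=B_i(Y)$. Let $W$ be the event of winning. We may assume $\Pr(W)>0$, and we write $\Pr(W)=e^{-L}$. Let $P$ be the distribution conditioned on $W$. Its relative entropy with respect to $\mu^n$ is $\KL{P}{\mu^n}=L$. Our goal is a lower bound on $L$.

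The Hellinger distance between nonnegative measures on a finite set is given by
$$H^2(m,m')=\sum_z\big(\sqrt{m(z)}-\sqrt{m'(z)}\big)^2 .$$
We write $m(f)=\sum_z m(z)f(z)$, and $|m|$ for the total mass. Besides the chain rule and convexity of relative entropy, we use the following standard facts.
\begin{enumerate}
\item[(F1)] $H$ is a metric and does not increase when we pass to marginals. We have $H^2(m,m')\leq\|m-m'\|_1$. For probability distributions, $\|m-m'\|_1\leq 2H(m,m')$ and $H^2(m,m')\leq\KL{m}{m'}$, and $H^2$ is subadditive over products.
\item[(F2)] If $0\leq f\leq1$, then $|\sqrt{m(f)}-\sqrt{m'(f)}|\leq H(m,m')$. Hence $m'(f)\leq 2m(f)+2H^2(m,m')$.
\item[(F3)] If $\rho=\rho_1\times\dots\times\rho_n$, then $\sum_i\KL{\pi_i}{\rho_i}\leq\KL{\pi}{\rho}$, where $\pi_i$ are the marginals of $\pi$. The mutual information of two variables is at most the relative entropy of their joint law with respect to any product law.
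\item[(F4)] If an event has probability $0$ under the joint law of $(U,U')$ and probability $\beta$ under the product of the marginals, then $I(U;U')\geq\beta$. This follows from (F1) and (F2).
\end{enumerate}

In Section~\ref{sec:exp}, the role of the SDP is played by a version of the relaxation of Barak et al.~\cite{BHHRRS}.

\begin{definition}[Fractional Solution]
A fractional solution consists of a finite set $\Theta$ of states and, for every vertex $v$, a probability distribution $\alpha_v$ on $\Theta$ and an answer $a_v(\theta)$ for each state $\theta$. Its cost is
$$\E_{(x,y)\sim\mu}\big[H^2(\alpha_x,\alpha_y)+\mathrm{err}_{xy}\big],\qquad\text{where}\quad
\mathrm{err}_{xy}=\sum_{\theta:\;V(x,y,a_x(\theta),a_y(\theta))=0}\min(\alpha_x(\theta),\alpha_y(\theta)).$$
\end{definition}

\section{Algorithm for Free Games}\label{sec:free}

In this section $G$ is free, so
\begin{equation}\label{eq:split}
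L=\KL{P_X}{\mu_X^n}+\E_{u\sim P_X}\KL{P_{Y|X=u}}{\mu_Y^n}\geq\KL{P_X}{\mu_X^n}+I_P(X;Y).
\end{equation}
The following algorithm produces a randomized strategy for $G$.

\algrule
\noindent\textbf{Rounding Algorithm for Free Games}
\begin{enumerate}
\item[] \textbf{Initialization}
\item Draw an \emph{initial vertex} $u\in\cX^n$ from $P_X$, and a uniform coordinate $i\in[n]$.
\item Let $\nu$ be the law of $(Y_i,B_i)$ under $P$, given $X=u$.
\item[] \textbf{Propagation}
\item On question $y$, Bob draws his answer from $\nu(\cdot\,|\,y)$. If this is undefined, he answers arbitrarily.
\item On question $x$, Alice gives an answer $a$ that minimizes $\nu\{(y,b):V(x,y,a,b)=0\}$. Denote the minimum by $\ell_{i,x}(u)$.
\end{enumerate}
\algrule

For a family of functions $f_{i,x}$ on the support of $P_X$, we write
$$\langle f\rangle=\sum_{i=1}^n\sum_{x\in\cX}\mu_X(x)\,\E_{u\sim P_X}f_{i,x}(u).$$

\begin{lemma}\label{lem:loss}
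The strategy loses with probability at most $2(\langle\ell\rangle+L)/n$.
\end{lemma}
\begin{proof}
Fix $u$ and $i$. Let $f(y)$ be the probability of losing when Bob receives $y$ and Alice receives $x\sim\mu_X$. The average of $f$ under $P_{Y_i|X=u}$ is $\sum_x\mu_X(x)\ell_{i,x}(u)$. By (F1) and (F2),
$$\mu_Y(f)\leq2\sum_x\mu_X(x)\ell_{i,x}(u)+2\KL{P_{Y_i|X=u}}{\mu_Y}.$$
Average over $u$ and $i$, and apply (F3) and~(\ref{eq:split}).
\end{proof}

It remains to show that $\langle\ell\rangle=O(sL)$. A \emph{batch} of size $t$ is a sequence $Y^1,\dots,Y^t$ drawn independently from $P_{Y|X}$, given $X$. The batch \emph{refutes} the pair $(i,x)$ if no answer $a$ satisfies
$$V\big(x,Y^j_i,a,B_i(Y^j)\big)=1\quad\text{for all } j\leq t.$$
The pair $(i,X_i)$ is never refuted, because the answer $A_i(X)$ passes all these checks. So a batch that refutes many pairs carries much information about $X$. On the other hand, it carries at most $tL$.

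For $k\geq0$, let $p_{k,i,x}(u)$ be the probability that a batch of size $2^k$ refutes $(i,x)$, given $X=u$. Suppressing $i$, $x$ and $u$, put
$$S_2=\sum_{k\geq0}2^{-k}p_k^2,\qquad S_4=\sum_{k\geq0}2^{-k}p_k^4,\qquad s_A=\ln(2|\cA|).$$
The first inequality in the next lemma rests on the union bound known as Occam's razor~\cite{BEHW}. Best responses to samples are also used to approximate free games in~\cite{AIM}.

\begin{lemma}\label{lem:occam}
For all $i$, $x$ and $u$, we have $\ell\leq4s_AS_2$ and $S_2\leq32S_4$.
\end{lemma}
\begin{proof}
If $\ell=0$, then every $p_k$ is zero. Otherwise $1-p_k\leq|\cA|\exp(-2^k\ell)$. So there is a first index $m$ with $p_m\geq1/2$, and $2^m\leq2s_A/\ell$. Since $p_k$ is nondecreasing, $S_2\geq2^{-m}/2$ and $S_4\geq2^{-m}/8$. This gives the first claim.

Let $k<m$. If a batch does not refute $(i,x)$, then neither does any part of it. Hence
$$1/2<1-p_{m-1}\leq(1-p_k)^{2^{m-1-k}}.$$
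Thus $p_k\leq2^{k+1-m}\ln2$, and $p_k^2\leq2\cdot4^{k-m}$. The terms of $S_2$ with $k<m$ therefore add up to at most $2\cdot2^{-m}$, and so do the terms with $k\geq m$. We get $S_2\leq4\cdot2^{-m}\leq32S_4$.
\end{proof}

Treating each batch size separately would lose a factor of $\log(1/\varepsilon)$. To avoid this loss, we show that different sizes consume different parts of the information $I(X;Y)$. The telescoping below is modeled on the converse for multilevel diversity coding~\cite{RYH}.

Let $\pi$ be a distribution on the support of $P_X$. Let $I_k(\pi)=I(X;Z)$, where $X\sim\pi$ and $Z$ is a batch of size $2^{k+1}$. Batches are always generated by the same channel $P_{Y|X}$. The halves of a batch are independent given $X$, so $I_{k+1}(\pi)\leq2I_k(\pi)$. Define
$$\Delta(\pi)=\min_{\rho=\rho_1\times\dots\times\rho_n}\Big[\KL{\pi}{\rho}+\sum_{i=1}^n\sum_{x\in\cX}\big(\mu_X(x)-\rho_i(x)\big)_+\Big],$$
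where $\rho$ ranges over product distributions on $\cX^n$. This measures how far $\pi$ is from $\mu_X^n$, but lets us change any coordinate completely at unit cost. Put $c_0=1/384$, and let $\Phi_k$ be the minimum of
$$\sum_\tau w_\tau\big(I_k(\pi^\tau)+c_0\Delta(\pi^\tau)\big)$$
over all representations of $P_X$ as a finite mixture $\sum_\tau w_\tau\pi^\tau$.

Both minima are attained. Indeed, relative entropy is jointly lower semicontinuous and $\rho$ ranges over a compact set. So the first minimum exists, and $\Delta$ is bounded and lower semicontinuous. The function $I_k$ is continuous, and by Carath\'eodory's theorem a bounded number of components suffices.

For every $k$, fix an optimal mixture with positive weights. Call its components \emph{$k$-stable}, and let $d_k=\sum_\tau w_\tau\Delta(\pi^\tau)$.

\begin{lemma}\label{lem:tele}
$\sum_{k\geq0}2^{-k}d_k\leq4L/c_0$.
\end{lemma}
\begin{proof}
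Using the $k$-th mixture as a candidate for $\Phi_{k+1}$, we get $\Phi_{k+1}\leq2\Phi_k-c_0d_k$. Divide by $2^{k+1}$ and sum over $k$. Since $\Phi_k\geq0$, this gives $c_0\sum_k2^{-k}d_k\leq2\Phi_0$. The mixture with one component shows that $\Phi_0\leq2I_P(X;Y)+c_0\KL{P_X}{\mu_X^n}$, which is at most $2L$ by~(\ref{eq:split}).
\end{proof}

We say that $\pi$ \emph{reaches} the pair $(i,x)$ if $\pi_i(x)\geq\mu_X(x)/4$.

\begin{lemma}\label{lem:reach}
For every $\pi$, we have $\sum_i\mu_X\{x:\pi\text{ does not reach }(i,x)\}\leq4\Delta(\pi)$.
\end{lemma}
\begin{proof}
Let $\rho$ attain $\Delta(\pi)$, let $N_i$ be the $i$-th set in the statement, and let $t_i=\sum_x(\mu_X(x)-\rho_i(x))_+$. By (F1) and (F2),
$$\mu_X(N_i)\leq\rho_i(N_i)+t_i\leq2\pi_i(N_i)+2\KL{\pi_i}{\rho_i}+t_i.$$
Since $2\pi_i(N_i)\leq\mu_X(N_i)/2$, we get $\mu_X(N_i)\leq4\KL{\pi_i}{\rho_i}+2t_i$. Sum over $i$ and use (F3).
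\end{proof}

The second half of the next proof uses the known connection between convex envelopes and maximal correlation; see~\cite{AGKN}.

\begin{lemma}\label{lem:stable}
If $\pi$ is $k$-stable and reaches $(i,x)$, then $\E_\pi\, p_{k,i,x}^4\leq6c_0\,\E_\pi\, p_{k,i,x}^2$.
\end{lemma}
\begin{proof}
Let $X\sim\pi$, and let $Z$ be a batch of size $2^{k+1}$. Consider any finite random variable $U$ that is independent of $Z$ given $X$. Denote by $\pi|U$ the law of $X$ given $U$. Splitting $\pi$ into these laws cannot improve the optimal mixture. Since $I_k(\pi)-\E\, I_k(\pi|U)=I(U;Z)$, we have
\begin{equation}\label{eq:stable}
I(U;Z)\leq c_0\big(\E\,\Delta(\pi|U)-\Delta(\pi)\big).
\end{equation}
Let $F$ be the indicator of the event that both halves of $Z$ refute $(i,x)$. Put $f(u)=\E[F\,|\,X=u]=p_{k,i,x}(u)^2$ and $\bar f=\E_\pi f$. We may assume that $\bar f>0$. Let $\rho$ attain $\Delta(\pi)$. We apply~(\ref{eq:stable}) twice.

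First, let $U$ be the indicator of $X_i=x$. The law $\rho|U$ is a product distribution, and we use it as a candidate for $\Delta(\pi|U)$. By the chain rule, the relative entropy term does not increase on average. The second term increases by at most $1$ if $U=1$, and by at most $\mu_X(x)$ if $U=0$. So the right side of~(\ref{eq:stable}) is at most $c_0(\pi_i(x)+\mu_X(x))\leq5c_0\pi_i(x)$. The event $U=F=1$ is impossible, so by (F4) the left side is at least $\pi_i(x)\bar f$. Hence $\bar f\leq5c_0$.

Second, for small $\xi>0$, let $U=\pm1$ with conditional probabilities $\frac12(1\pm\xi(f(X)-\bar f))$. Keeping the same $\rho$, we see that the right side of~(\ref{eq:stable}) is at most $c_0I(U;X)$. Let $v=\Var_\pi f$. The variable $U$ is uniform and $\Pr(F=1\,|\,U=\pm1)=\bar f\pm\xi v$. Therefore, as $\xi\to0$,
$$I(U;X)=\frac{\xi^2v}{2}+o(\xi^2),\qquad I(U;Z)\geq I(U;F)=\frac{\xi^2v^2}{2\bar f(1-\bar f)}+o(\xi^2).$$
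It follows that $v\leq c_0\bar f$. Finally, $\E_\pi f^2=v+\bar f^2\leq6c_0\bar f$.
\end{proof}

\begin{theorem}\label{thm:free}
There is an absolute constant $c>0$ such that, for every free game $G$ with $\val(G)\leq1-\varepsilon$ and every $n\geq1$,
$$\val(G^n)\leq\exp\left(-\frac{c\,\varepsilon n}{\ln(2\min(|\cA|,|\cB|))}\right).$$
\end{theorem}
\begin{proof}
By symmetry, assume that $|\cA|\leq|\cB|$. Decompose $P_X$ into its $k$-stable components. In each component, apply Lemma~\ref{lem:stable} to the pairs that are reached. For the other pairs, use $p_k\leq 1$ and Lemma~\ref{lem:reach}. We get
$$\langle p_k^4\rangle\leq6c_0\langle p_k^2\rangle+4d_k .$$
Multiply by $2^{-k}$ and sum over $k$. By Lemmas~\ref{lem:occam} and~\ref{lem:tele},
$$\langle S_2\rangle\leq32\langle S_4\rangle\leq192c_0\langle S_2\rangle+512L/c_0=\tfrac12\langle S_2\rangle+512L/c_0.$$
Since $\langle S_2\rangle\leq2n$ is finite, we conclude that $\langle S_2\rangle=O(L)$, and so $\langle\ell\rangle=O(s_AL)$. Every strategy for $G$ loses with probability at least $\varepsilon$. Thus Lemma~\ref{lem:loss} gives $\varepsilon n=O(s_AL)$.
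\end{proof}

\section{Algorithm for Expanders}\label{sec:exp}

Now let the graph of $G$ be a $\lambda$-expander. We first round a fractional solution. Then we construct one from the strategy for $G^n$. The first three steps below follow~\cite{MM}. The last step is correlated sampling~\cite{KT,Hol}.

\algrule
\noindent\textbf{Rounding Algorithm for Expanders}
\begin{enumerate}
\item[] \textbf{Input:} a fractional solution of cost $\delta$.
\item[] \textbf{Initialization}
\item Draw a random initial vertex $u$ and an initial state $\theta\sim\alpha_u$. Thus $\theta$ has law $\bar\alpha=\E_v\alpha_v$.
\item Draw a threshold $t$ uniformly from $[1/4,1/2]$.
\item[] \textbf{Propagation}
\item Let $h(v)=\sqrt{\alpha_v(\theta)/\bar\alpha(\theta)}$ and $S=\{v:h(v)\geq t\}$. Each $v\in S$ answers $a_v(\theta)$.
\item[] \textbf{Completion}
\item Draw independent uniform pairs $(\theta_1,t_1),(\theta_2,t_2),\dots$ from $\Theta\times[0,1]$. Each $v\notin S$ answers $a_v(\theta_j)$ for the first $j$ with $t_j<\alpha_v(\theta_j)$.
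\end{enumerate}
\algrule

\begin{lemma}\label{lem:round}
The resulting strategy loses with probability at most $34\delta/\sqrt\lambda$.
\end{lemma}
\begin{proof}
Averaging over $\theta$ and a random edge, we have $\E(h(x)-h(y))^2=\E\, H^2(\alpha_x,\alpha_y)\leq\delta$. For every $\theta$, we have $\E_vh^2=1$, and so by~(\ref{eq:gap})
$$\E_v(h-1)^2=2(1-\E_vh)\leq2\Var_vh\leq\E_{(x,y)}(h(x)-h(y))^2/\lambda.$$
Let $N$ be the event that the random edge has an endpoint with $h<1/2$. By Markov's inequality, $\Pr(N)\leq8\delta/\lambda$. We consider three kinds of edges.
\begin{itemize}
\item Both endpoints are in $S$. Then $\bar\alpha(\theta)\leq16\min(\alpha_x(\theta),\alpha_y(\theta))$. So these edges contribute at most $16\,\E\,\mathrm{err}_{xy}\leq16\delta$ to the loss.
\item Exactly one endpoint is in $S$. Then $N$ occurs, and $t$ lies between $h(x)$ and $h(y)$. By Cauchy--Schwarz, this has probability at most $4\,\E[\mathbf 1_N|h(x)-h(y)|]\leq4\sqrt8\,\delta/\sqrt\lambda$.
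\item Neither endpoint is in $S$. Then $N$ occurs. Consider the first pair $(\theta_j,t_j)$ that at least one endpoint accepts. The players can lose only if the other endpoint does not accept it, or if both accept it and their answers fail. Since $\sum_\theta\max(\alpha_x(\theta),\alpha_y(\theta))\geq1$, this has probability at most $\|\alpha_x-\alpha_y\|_1+\mathrm{err}_{xy}$. So these edges contribute at most $2\,\E[\mathbf 1_NH(\alpha_x,\alpha_y)]+\delta\leq2\sqrt8\,\delta/\sqrt\lambda+\delta$.
\end{itemize}
The claim follows, because $\lambda\leq1$ and $6\sqrt8<17$.
\end{proof}

We now construct a fractional solution. As in~\cite{Raz98,Hol}, a state consists of hints that break the dependence between the players, together with the answers in a few tested coordinates. Testing uniformly random coordinates would cost a factor of $1/\varepsilon$. Instead we test mainly those coordinates in which independently sampled answers are likely to fail. This choice depends on the hints, so we must also show that changing one hint rarely changes it.

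\paragraph{Hints.} Fix an integer $K\geq2$, and let $\delta_0=L/n+2^{-K}$. A \emph{hint} is a pair $\omega=(e,r)$, where $e=(x,y)$ is an edge and $r\in\{-K,\dots,K\}$. It defines a product distribution $\sigma_\omega$ on $\cX\times\cY$ as follows. Let $\eta_0=0$, and let $\eta_r=2^{|r|-K}$ for $r\neq0$. Start from $(x,y)$. If $r>0$, then with probability $\eta_r$ replace $y$ by a sample from $\mu(\cdot\,|\,x)$. If $r<0$, then with probability $\eta_r$ replace $x$ by a sample from $\mu(\cdot\,|\,y)$. Thus $\sigma_{(e,0)}$ is the point mass at $e$, while $\sigma_{(e,K)}$ depends only on $x$ and $\sigma_{(e,-K)}$ depends only on $y$.

Let $Q$ be the following distribution. Draw independent hints $\Omega_j=(e_j,r_j)$ for $j\in[n]$, with $e_j\sim\mu$ and an independent uniform $r_j$. Then draw $(X,Y)$ from $\sigma_\Omega=\prod_j\sigma_{\Omega_j}$. For any fixed $r_1,\dots,r_n$, the questions have law $\mu^n$. We extend $P$ to the hints by setting $P=Q(\cdot\,|\,W)$.

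\paragraph{Tests.} Put $\gamma=1/(4\sqrt q)$ and $\kappa=2K/\gamma$. We generate a transcript $T=(T_1,\dots,T_n)$, one entry at a time. Given $\Omega$ and $T_{<j}$, let $\zeta_j$ be the law of $(A_j,B_j)$ under $\sigma_\Omega$, conditioned on $W$ and on the answers recorded in $T_{<j}$. If $\Omega_j=((x,y),0)$, define the \emph{risk} $R_j$ as the probability that $V(x,y,a,b)=0$ when $a$ and $b$ are drawn independently from the two marginals of $\zeta_j$. In this case let
$$w_j=\tfrac12\exp\big(-\kappa(\gamma-\sqrt{R_j})_+\big).$$
If $r_j\neq0$, or if $\zeta_j$ is undefined, let $R_j=w_j=0$. Using a fresh coin, set $T_j=(A_j,B_j)$ with probability $w_j$, and $T_j=\bot$ otherwise.

The bias of each coin depends only on $\Omega$ and the earlier entries. Hence $\zeta_j$ is the law of $(A_j,B_j)$ under $P$, given $\Omega$ and $T_{<j}$. Conditioning in order to remove correlations is familiar from~\cite{BRS}, and the smooth choice of $w_j$ resembles the exponential mechanism of~\cite{MT}.

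\begin{lemma}\label{lem:tests}
Under $P$, we have $\sum_j\Pr(R_j\geq\gamma^2)\leq32qL$ and
$$J:=\E\,\KL{P_{XY|\Omega,T}}{\sigma_\Omega}=O(q^2n\delta_0).$$
\end{lemma}
\begin{proof}
The variables $X$ and $Y$ are independent under $\sigma_\Omega$. By (F3),
$$I(X;Y\,|\,\Omega)\leq\E\,\KL{P_{XY|\Omega}}{\sigma_\Omega}\leq\KL PQ=L.$$
Fix $\Omega$ and $T_{<j}$. Since $A_j$ is a function of $X$ and $B_j$ is a function of $Y$, the chain rule gives $I(X;Y)\geq I(A_j;B_j)+I(X;Y\,|\,A_j,B_j)$. The true answers always win, so $I(A_j;B_j)\geq R_j$ by (F4). Thus step $j$ lowers the conditional mutual information of $X$ and $Y$ by at least $\E\, w_jR_j$, and
$$\sum_j\E\, w_jR_j\leq L.$$
The first claim follows, since $w_j=1/2$ when $R_j\geq\gamma^2$.

If $R_j\leq\gamma^2/4$, then $w_j\leq e^{-K}$. So in all cases $w_j\leq e^{-K}+64q\,w_jR_j$. Also $I(X,Y;T_j\,|\,\Omega,T_{<j})\leq\ln q\cdot\E\, w_j$. Therefore
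$$J\leq L+I(X,Y;T\,|\,\Omega)\leq L+(ne^{-K}+64qL)\ln q.$$
\end{proof}

Fix a coordinate $i$. For hints $\omega$ and $\omega'$, define a measure $m^\omega_{\omega'}$ on tuples $(\Omega_{-i},T_{<i},X,Y)$ as follows.
\begin{itemize}
\item Draw the hints $\Omega_{-i}$ in the other coordinates from $Q$.
\item Draw the questions as if $\Omega_i=\omega'$.
\item Generate $T_{<i}$ from the answers to these questions, but compute the biases $w_j$ as if $\Omega_i=\omega$.
\item Multiply the resulting law by $e^L\mathbf 1_W$.
\end{itemize}
This measure depends on $\omega$ and $\omega'$ only through $\sigma_\omega$ and $\sigma_{\omega'}$. Its total mass is $e^LQ(W\,|\,\Omega_i=\omega')$. For $\omega'=(e,r)$, the average of this mass over $e\sim\mu$ is $1$. Write $m_\omega=m^\omega_\omega$. Then
\begin{equation}\label{eq:slice}
P\big(\Omega_i=(e,r),\;\cdot\;\big)=\frac{\mu(e)}{2K+1}\,m_{(e,r)}(\cdot).
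\end{equation}
Let $H_A$ denote the Hellinger distance between the marginals on $(\Omega_{-i},T_{<i},X)$. Define $H_B$ in the same way, with $Y$ in place of $X$.

We first change the law of the questions and keep the rule for the tests fixed.

\begin{lemma}\label{lem:fixed}
With $(r,r')$ ranging over the ordered pairs in $\{0,\dots,K\}$ such that $|r-r'|=1$,
$$\sum_{i=1}^n\sum_{(r,r')}\E_{e\sim\mu}\,H_A^2\big(m_{(e,r)},m^{(e,r)}_{(e,r')}\big)\leq4(2K+1)J+4n2^{-K}.$$
\end{lemma}
\begin{proof}
Let $e=(x,y)$, $\omega=(e,r)$ and $\omega'=(e,r')$. If $r=0$, then $m^\omega_{\omega'}=(1-\eta_1)m_\omega+\eta_1m^\omega_{(e,K)}$. So the expected $\ell_1$ distance between $m_\omega$ and $m^\omega_{\omega'}$ is at most $2\eta_1=4\cdot2^{-K}$. By (F1), this accounts for the last term.

Suppose that $r\geq1$. Let $\sigma$ and $\sigma'$ be the laws of Bob's question under $\sigma_\omega$ and $\sigma_{\omega'}$. Fix a value $z$ of $(\Omega_{-i},T_{<i},X)$. For each neighbor $y'$ of $x$, put $g(y')=m^\omega_{((x,y'),0)}(z)$. Then $m_\omega(z)=\sigma(g)$ and $m^\omega_{\omega'}(z)=\sigma'(g)$. Let $\psi=(\sqrt g-\sqrt{\sigma(g)})^2$. By the triangle inequality in $L^2(\sigma')$,
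$$\big(\sqrt{\sigma'(g)}-\sqrt{\sigma(g)}\big)^2\leq\sigma'(\psi).$$
If $r<K$, then $\eta_r\leq1/2$ and $\eta_{r'}\leq2\eta_r$, so $\sigma'\leq2\sigma$. If $r=K$, then $\sigma$ and $\psi$ do not depend on $y$, and the average of $\sigma'$ over $y\sim\mu(\cdot\,|\,x)$ is $\sigma$. In both cases, $\E_e\sigma'(\psi)\leq2\,\E_e\sigma(\psi)$.

If $\sigma(g)=0$, then $\sigma(\psi)=0$. Otherwise the law of $Y_i$ under $P$, given $\Omega_i=\omega$ and $z$, has density $g/\sigma(g)$ with respect to $\sigma$. Hence
$$\sigma(\psi)=m_\omega(z)\,H^2(P_{Y_i|\omega,z},\sigma)\leq m_\omega(z)\,\KL{P_{Y_i|\omega,z}}{\sigma}.$$
Sum over $z$ and over the pairs $(r,r')$ with $r\geq1$. Each $r$ occurs at most twice. By~(\ref{eq:slice}), coordinate $i$ contributes at most
$$4(2K+1)\,\E\,\KL{P_{Y_i|\Omega,T_{<i},X}}{Q_{Y_i|\Omega}}.$$
By convexity, this can only increase when we replace $T_{<i}$ by $T$. By (F3) and the chain rule, the sum over $i$ is then at most $4(2K+1)J$.
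\end{proof}

Next we let the rule for the tests change as well.

\begin{lemma}\label{lem:rule}
For every coordinate $i$ and all hints $\omega,\omega'$,
$$H_A^2(m_\omega,m_{\omega'})\leq17\kappa^2\Big(H_A^2(m_\omega,m^\omega_{\omega'})+H_A^2(m_{\omega'},m^{\omega'}_\omega)\Big).$$
\end{lemma}
\begin{proof}
Both sides are sums over $\Omega_{-i}$, so we fix $\Omega_{-i}$. Consider the tree that reveals $T_1,\dots,T_{i-1}$ and then $X$. We treat the last step as a test that is performed with probability $1$.

For a node of the tree, consider the winning question tuples that are consistent with the values revealed so far. Let $F$ and $F'$ be their probabilities under the hints $\omega$ and $\omega'$, multiplied by $e^LQ(\Omega_{-i})$. Let $p$ and $p'$ be the products of the probabilities of the coin outcomes on the path to the node, computed with $\omega$ and with $\omega'$. The measures $m_\omega$, $m^\omega_{\omega'}$, $m^{\omega'}_\omega$, $m_{\omega'}$ give the node the masses $Fp$, $F'p$, $Fp'$, $F'p'$, respectively. Put $\Gamma=\sqrt{FF'}$, and let $h_0^2$ be the value of $(\sqrt F-\sqrt{F'})^2$ at the root.

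Consider an internal node with $\Gamma>0$. Let $w,w'$ be the two probabilities of performing the next test. Let $\zeta,\zeta'$ be the two conditional laws of the tested variable, and let $h=H(\zeta,\zeta')$. The child $\bot$ has the same value of $\Gamma$ as its parent. The values at the other children add up to $\Gamma(1-h^2/2)$. Recall that $H^2(m,m')=|m|+|m'|-2\sum\sqrt{mm'}$. Telescoping $\Gamma p$ and $\Gamma p'$ down the tree, we obtain
\begin{equation}\label{eq:tree}
H_A^2(m_\omega,m^\omega_{\omega'})=h_0^2+\sum\Gamma pw\,h^2,\qquad
H_A^2(m_{\omega'},m^{\omega'}_\omega)=h_0^2+\sum\Gamma p'w'h^2,
\end{equation}
where the sums run over the internal nodes with $\Gamma>0$.

To compare $m_\omega$ with $m_{\omega'}$, we use the harmonic mean $\phi(p,p')=2pp'/(p+p')\leq\sqrt{pp'}$, with $\phi(0,0)=0$. Telescoping $\Gamma\phi(p,p')$ gives
\begin{equation}\label{eq:harm}
H_A^2(m_\omega,m_{\omega'})\leq h_0^2+\sum\Gamma\big(2b+\phi(pw,p'w')h^2\big),
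\end{equation}
where
$$b=\phi(p,p')-\phi(pw,p'w')-\phi\big(p(1-w),p'(1-w')\big).$$
If $w=w'$ or $pp'=0$, then $b=0$. Otherwise $w,w'\in(0,1/2]$. Put $\beta=p/(p+p')$ and $\bar w=\beta w+(1-\beta)w'$. A direct computation gives
$$b=\phi(p,p')\,\frac{\beta(1-\beta)(w-w')^2}{\bar w(1-\bar w)}.$$
We have $\phi(p,p')\leq2\min(p,p')$, $\bar w\geq\beta(1-\beta)\max(w,w')$ and $1-\bar w\geq1/2$. Also $|w-w'|\leq\max(w,w')\,|\ln(w/w')|$. Therefore
$$b\leq4\min(p,p')\max(w,w')\ln^2(w/w')\leq4(pw+p'w')\ln^2(w/w').$$
The two risks $R,R'$ at this node are the probabilities of one event under the products of the marginals of $\zeta$ and of $\zeta'$. By (F1) and (F2), $|\sqrt R-\sqrt{R'}|\leq\sqrt2\,h$. Hence $\ln^2(w/w')\leq2\kappa^2h^2$.

Since $\phi(pw,p'w')\leq pw+p'w'$ and $\kappa\geq1$, each summand in~(\ref{eq:harm}) is at most $17\kappa^2\Gamma(pw+p'w')h^2$. Comparing with~(\ref{eq:tree}) finishes the proof.
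\end{proof}

For an edge $e=(x,y)$, write $m_e=m_{(e,0)}$, $m_x=m_{(e,K)}$ and $m_y=m_{(e,-K)}$. The measure $m_x$ does not depend on $y$, and $m_y$ does not depend on $x$.

\begin{corollary}\label{cor:coord}
There is a coordinate $i$ for which
$$\delta_1:=\E_{e\sim\mu}\big[H_A^2(m_e,m_x)+H_B^2(m_e,m_y)+m_e(R_i\geq\gamma^2)\big]+\KL{P_{X_iY_i}}{\mu}=O(q^3K^4\delta_0).$$
\end{corollary}
\begin{proof}
We bound the sum of each term over $i$. By the triangle inequality and Cauchy--Schwarz,
$$H_A^2(m_e,m_x)\leq K\sum_{r=0}^{K-1}H_A^2(m_{(e,r)},m_{(e,r+1)}).$$
By Lemmas~\ref{lem:rule}, \ref{lem:fixed} and~\ref{lem:tests}, the first term sums to $O(K\kappa^2\cdot Kq^2n\delta_0)=O(q^3K^4n\delta_0)$. The second term is symmetric. The third sums to at most $32(2K+1)qL$, by~(\ref{eq:slice}) and Lemma~\ref{lem:tests}. The last sums to at most $L$, by (F3).
\end{proof}

\begin{lemma}\label{lem:frac}
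The game $G$ has a fractional solution of cost $O(q^4K^4\delta_0)$.
\end{lemma}
\begin{proof}
Take $i$ from Corollary~\ref{cor:coord}. The states are the values $\theta$ of $(\Omega_{-i},T_{<i})$. Write $\hat m=m/|m|$, and let $\hat m$ be an arbitrary distribution if $|m|=0$. Let $\alpha_v$ be the law of $\theta$ under $\hat m_v$. Let $a_x(\theta)$ be a most likely value of $A_i$ under $\hat m_x$ given $\theta$. Define $a_y(\theta)$ in the same way from $B_i$ and $\hat m_y$.

We have $|m_e|=P_{X_iY_i}(e)/\mu(e)$. So the edges with $|m_e|<1/4$ have measure at most $4H^2(P_{X_iY_i},\mu)\leq4\delta_1$. Every edge costs at most $3$, so these edges contribute at most $12\delta_1$.

Consider an edge $e=(x,y)$ with $|m_e|\geq1/4$. Normalizing two vectors to unit length multiplies their distance by at most $2$ divided by the length of the first. Hence
$$h_A:=H_A(\hat m_e,\hat m_x)\leq4H_A(m_e,m_x),\qquad h_B:=H_B(\hat m_e,\hat m_y)\leq4H_B(m_e,m_y).$$
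(These bounds are trivial if $m_x$, respectively $m_y$, is zero.) In particular, $H^2(\alpha_x,\alpha_y)\leq2h_A^2+2h_B^2$.

Let $E_A$ be the set of states $\theta$ of positive $\hat m_e$-probability such that $\hat m_e(A_i=a_x(\theta)\,|\,\theta)<1/(4|\cA|)$. Let $E'$ be the event that $\theta\in E_A$ and $A_i=a_x(\theta)$. Then $\hat m_x(E_A)\leq|\cA|\,\hat m_x(E')$ and $|\cA|\,\hat m_e(E')\leq\hat m_e(E_A)/4$. Applying (F2) twice, we get
$$\sqrt{\hat m_e(E_A)}\leq\sqrt{|\cA|\,\hat m_x(E')}+h_A\leq\tfrac12\sqrt{\hat m_e(E_A)}+2\sqrt{|\cA|}\,h_A.$$
Thus $\hat m_e(E_A)\leq16qh_A^2$. Similarly, $\hat m_e(E_B)\leq16qh_B^2$ for Bob's analogous set $E_B$.

Let $E$ be the set of states in which the answers $a_x(\theta),a_y(\theta)$ lose. The law of $(A_i,B_i)$ under $\hat m_e$ given $\theta$ is $\zeta_i$, computed with $\Omega_i=(e,0)$. So every state of positive $\hat m_e$-probability in $E\setminus(E_A\cup E_B)$ has $R_i\geq1/(16q)=\gamma^2$. By (F2),
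$$\mathrm{err}_{xy}\leq\hat m_x(E)\leq2\hat m_e(E)+2h_A^2\leq8\,m_e(R_i\geq\gamma^2)+34q(h_A^2+h_B^2).$$
Averaging over the edges, we find that the cost is $O(q\delta_1)$.
\end{proof}

\begin{theorem}\label{thm:exp}
There is an absolute constant $c>0$ with the following property. Let $G$ be a game with an arbitrary predicate on a $\lambda$-expander, with $q=|\cA||\cB|\geq2$ and $\val(G)\leq1-\varepsilon<1$. Then for every $n\geq1$,
$$\val(G^n)\leq\exp\left(-\frac{c\,\varepsilon\sqrt\lambda\;n}{q^4\ln^4(q/\varepsilon\lambda)}\right).$$
\end{theorem}
\begin{proof}
Run the rounding algorithm on the solution from Lemma~\ref{lem:frac}. By Lemma~\ref{lem:round}, there is an absolute constant $C$ such that, for every $K\geq2$,
$$\varepsilon\sqrt\lambda\leq Cq^4K^4\left(\frac Ln+2^{-K}\right).$$
Take $K=\lceil C'\ln(q/\varepsilon\lambda)\rceil$. If the absolute constant $C'$ is large enough, then $Cq^4K^42^{-K}\leq\varepsilon\sqrt\lambda/2$. Therefore $L\geq\varepsilon\sqrt\lambda\,n/(2Cq^4K^4)$.
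\end{proof}

\end{document}
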